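\documentclass[12pt, draftclsnofoot, onecolumn]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noadjust]{cite}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\gn}{\mathsf{g}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\poly}{poly}

\begin{document}
\title{Spatially-Coupled Kernel Codes Achieve the Channel Dispersion in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A family of concatenated codes, called spatially-coupled kernel codes (SC-KCs), is constructed. For every discrete memoryless channel with capacity $\mathsf C$ and dispersion $\mathsf V_\epsilon$, an SC-KC of length $n$ carries $n\mathsf C-\sqrt{n\mathsf V_\epsilon}\,Q^{-1}(\epsilon)-o(\sqrt n)$ bits with block error probability at most $\epsilon$. Up to the $o(\sqrt n)$ term, no code of any complexity does better. Encoding and decoding take time $n^{1+O(1/\log\log n)}$ in the worst case. In comparison, polar codes with large kernels are known to come within $n^{1/2+\alpha}$ bits of $n\mathsf C$ for each fixed $\alpha>0$. The kernel of an SC-KC consists of chains of mutually delayed parity streams, in which a fluctuation of the noise only shifts the position of a decoding wave. As a result, the code pays for the fluctuation of the information density once, and all later decoding stages together cost $o(\sqrt n)$ bits.
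\end{abstract}

\section{Introduction}
Turbo codes \cite{turbo} and low-density parity-check (LDPC) codes \cite{ldpc} showed that simple decoders can operate near capacity. Spatial coupling turned this observation into theorems. Coupled LDPC codes achieve the capacity of all binary-input symmetric channels under belief propagation \cite{KRU}, and coupled MacKay--Neal codes do so with fixed degrees \cite{Kasai}. For turbo-like codes, threshold saturation on the binary erasure channel (BEC) was established in \cite{Moloudi}. Qiu \emph{et al.} \cite{Qiu} then proved that generalized spatially-coupled parallel concatenated codes (GSC-PCCs) achieve the BEC capacity as the repetition factor grows.

These results identify the limit of the rate. The loss at a given blocklength, which \cite{Qiu} examines numerically, is a finer question. Its information-theoretic answer is known \cite{Strassen,Hayashi,PPV}. On a discrete memoryless channel (DMC), the largest number of messages at blocklength $n$ and average block error probability $\epsilon$ satisfies
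\begin{align}\label{eq:normal}
\log \mathsf M^*(n,\epsilon)=n\mathsf C-\sqrt{n\mathsf V_\epsilon}\,Q^{-1}(\epsilon)+o(\sqrt n).
\end{align}
Here $Q$ is the Gaussian tail function. The dispersion $\mathsf V_\epsilon$ is the variance of the information density, minimized over the capacity-achieving inputs if $\epsilon<1/2$ and maximized otherwise.

On the BEC, random linear codes attain \eqref{eq:normal} with Gaussian elimination. On general channels, low-complexity results have concentrated on the exponent of the second term. Polar codes \cite{Arikan} lose $n^{1-c}$ bits for some $c>0$ \cite{GX,HAU}. With large kernels the loss drops to $n^{1/2+\alpha}$ for any fixed $\alpha>0$, at complexity $O(n\log n)$. This was proved for the BEC in \cite{FHMV}, for binary-input symmetric channels in \cite{GRY}, and for all DMCs in \cite{WD}. Reed--Muller codes lose $n^{1/2+o(1)}$ bits on the BEC under optimal decoding \cite{RM}.

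In this paper, we attain \eqref{eq:normal} itself, with the exact constant, in almost linear time. We know of no earlier code with an almost-linear-time decoder whose loss on the binary symmetric channel is even $O(\sqrt n)$. The contributions are the following.
\begin{itemize}
\item We show that a block of symbols can be split linearly into parts that share the fluctuation of the information density almost equally (Lemma \ref{lem:split}).
\item From these parts we build a coupled kernel whose output consists of few columns, each with many conditionally independent bits. The numbers of unknown bits in all columns respond linearly to the same fluctuation (Propositions \ref{prop:shape} and \ref{prop:margin}).
\item We compute the posterior probabilities of this kernel to accuracy $n^{-10}$ in time $n^{o(1)}$ (Proposition \ref{prop:pred}), although it is far too large for exhaustive search.
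\item We prove that the resulting codes attain \eqref{eq:normal} on every DMC in time $n^{1+O(1/\log\log n)}$ (Theorem \ref{thm:channel}). This follows from the corresponding statement for source coding with side information (Theorem \ref{thm:source}).
\end{itemize}

\section{Spatially-Coupled Kernel Codes}\label{sec:codes}
We first define the basic component, a chain of parity streams. We then assemble the kernel and describe encoding and decoding.

Logarithms are binary and $n$ is large. Let $\lambda=\lceil\log n\rceil$, let $\ell$ be the least power of two with $\ell\ge\log\lambda$, and let $\kappa$ be the largest power of two with $\kappa\le\lambda^{1/1000}$. A quantity is \emph{negligible} if it is $e^{-\Omega(\ell^2)}$, and an event holds \emph{typically} if it fails with negligible probability. Thus $\poly(\lambda)$ typical events typically hold together. The \emph{distance} between two laws is the total variation distance, and $\sd$ is the standard deviation.

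\subsection{Chains of Parity Streams}
\begin{definition}
A \emph{source} is a pair $(U,Y)$, possibly depending on $n$, with $U\in\F_2^a$, $a\le\lambda$, and $Y$ a string of $O(\lambda)$ bits, such that:

1) Given $Y$, the law of $U$ is a mixture of at most $\lambda^2$ uniform laws on affine subspaces. The weights are rational, and the mixture is computable in time $\poly(\lambda)$.

2) The variable $Z=-\log P(U|Y)-H(U|Y)$ satisfies $\E e^{|Z|/2}=O(1)$.
\end{definition}

For a block of independent symbols, $Z$ denotes the sum of these variables. We also use \emph{punctured bits}, which are independent uniform bits with no side information. The \emph{cost} of $X$ given $X'$ is $\iota(X|X')=-\log P(X|X')$. Costs and posterior laws are always conditioned on the side information and on all random choices made in the construction.

The \emph{stream} of a binary vector $W$ is the sequence of bits of $AW$, where $A$ is a fresh uniformly random invertible matrix. Positions outside a stream are \emph{blank}. Blanks count as zeros in the analysis and are deleted whenever bits are passed on.

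\begin{definition}\label{def:chain}
A \emph{chain} has inputs $W_1,\dots,W_b$, a spacing $\Delta$, a range $\Gamma\ge8\Delta$, and offsets
\[
o_l=\mu_l-l\Delta-\zeta_l .
\]
The $\mu_l\ge0$ are integers and the $\zeta_l\in\{0,\dots,\Delta-1\}$ are \emph{dithers}. Put $T=b\Delta+4\Gamma$ and append $2T$ punctured bits to each $W_l$. At time $u\in\mathbb Z$, the $l$-th stream emits its bit number $u+o_l+2T$. The $T$ times $-2\Gamma<u\le b\Delta+2\Gamma$ are \emph{main}. Bits emitted at other times are \emph{side bits} and are output one by one, in order of time.
\end{definition}

A chain is an invertible linear map, and the padding ensures that every stream has started by time $-3\Gamma$. With $W_l$ denoting the unpadded inputs, define
\begin{align}
c_l=\iota(W_l|W_1,\dots,W_{l-1}),\qquad \theta_l=c_l-o_l,\qquad w(u)=\#\{l:\theta_l>u\}.
\end{align}
When a chain is part of a larger map, $c_l$ is also conditioned on all earlier outputs. Stream $l$ looks uniform before its \emph{threshold} $\theta_l$ and is predictable afterwards. Hence $w(u)$ locates a decoding wave that runs through the chain.

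The inputs of the first chain come from the following lemma.
\begin{lemma}\label{lem:split}
For every $b\ge1$ and $\rho>0$ there are a constant $k_0$ and a random invertible linear map from $k_0$ source symbols and $O(1)$ punctured bits to vectors $W_1,\dots,W_b$ of fixed dimensions, such that
\[
\Var(c_l-Z/b)\le\rho^2k_0\quad\text{for all }l.
\]
Each $c_l-\E c_l$ has exponential tails, uniformly in $n$.
\end{lemma}
\begin{IEEEproof}See Appendix \ref{app:split}.\end{IEEEproof}

\subsection{The Coupled Kernel}
The kernel has a constant parameter $R$, a power of two. Implicit constants may depend on $R$ unless stated otherwise. Set
\begin{align}
G=\kappa,\quad L=\kappa^3,\quad \beta=\kappa^4,\quad q=\kappa^{22},\quad z=\kappa^{27}.
\end{align}
Let $J\le1004$ be the least integer with $G^{J-1}\ge\lambda\kappa^2$, and put $K=G^{J-1}L$.

A \emph{block} is an invertible linear map whose output is an ordered list of side bits and \emph{main columns}. Copies of a block have independent inputs, matrices and dithers, and are read in lockstep. Each step below takes $m$ copies of the previous block and leaves their side bits unchanged. It replaces each main column, or each run of main columns, by the output of the chains built from it. Chains built from the same columns also run in lockstep.

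Level $j=1,\dots,J$ consists of Step A followed by Step B, and Step C comes last. Number these steps $i=1,\dots,2J+1$ and let $\Lambda_i=\ell^{10^i}$. Table \ref{tab} lists the parameters. Note that $b\Delta=\Lambda_i\Gamma$ for all $i\ge2$.

\begin{table}[t]
\centering
\caption{Parameters of the Chains}\label{tab}
\begin{tabular}{ccccc}
\hline
Step & $b$ & $\Delta$ & $\Gamma$ & $m$\\ \hline
A, level $1$ & $R^2$ & $\kappa^{52}$ & $\ell^2\Delta$ & $\lfloor R^6\Delta^2/k_0\rfloor$\\
A, level $j\ge2$ & $G$ & $\kappa^{52}$ & $b\Delta/\Lambda_i$ & $(\Gamma G/(\ell^3L))^2$\\
B & $L$ & $\kappa^{32}$ & $b\Delta/\Lambda_i$ & $(\Gamma/(\ell^3q))^2$\\
C & $\Lambda_i\Gamma/\Delta$ & $2^{\lceil\log(8\lambda L\ell)\rceil}$ & $2K$ & $1$\\ \hline
\end{tabular}
\end{table}

\emph{\textbf{Step A, level 1:}} Take $m$ copies of the map of Lemma \ref{lem:split} with $b=R^2$ and $\rho=R^{-25}$. For $R=1$ use the identity and $k_0=1$. Form one chain whose $l$-th input collects all the $l$-th parts. Its streams share one uniform dither. The bits emitted in $q$ consecutive main times form a \emph{segment}.

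\emph{\textbf{Step A, level $j\ge2$:}} A main column of level $j-1$ consists of $G^{j-2}$ \emph{tables} of $L$ bits each. Form one chain for each table. Its $l$-th input collects, from the $m$ copies of the table, the bits whose index is $l$ modulo $G$. The streams have independent uniform dithers. Each stream is cut separately into segments of $q$ main times.

\emph{\textbf{Step B:}} Divide the segments into runs of $L$ consecutive ones, stream by stream if $j\ge2$. Form one chain for each run. Its $l$-th input collects the $m$ copies of the $l$-th segment, and its streams share one uniform dither. The $L$ bits emitted at a main time form a table. The $G^{j-1}$ tables emitted together form a main column of level $j$.

\emph{\textbf{Step C:}} Divide the main times of the last Step B into runs of $b$ consecutive ones. For each run, form a chain without dither whose inputs are the corresponding $b$ main columns of level $J$. The bits emitted at a main time form a main column of the kernel.

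In Step A we take $\mu_l=\lfloor\E c_l\rfloor$. In Steps B and C all $\mu_l$ equal $\lfloor\E(c_1+\dots+c_b)/b\rfloor$. For Steps A and B of levels $j\ge2$, the costs are also conditioned on the genie messages of Section \ref{sec:post}.

A \emph{cell} of level $j\ge2$ consists of the $m$ copies of one Step A stream and the Step B chains that they feed. At level $1$, the whole block is one cell. Each table of a main column comes from a different cell. A cell has at most $\kappa^{140}$ input symbols and punctured bits.

\subsection{Encoding}\label{sec:enc}
The code is defined on a tree. The root is $n$ copies of the source. Every other node is an \emph{instance} $(n',\pi)$. It consists of $n'$ bits for which the decoder holds guesses that are wrong independently, with known crossover probabilities $p_1,\dots,p_{n'}$ drawn independently from $\pi$. These probabilities are multiples of $2^{-20\lambda}$ in $[0,1/2]$. After subtracting the guesses, an instance is $n'$ copies of a source with $a=1$. Define
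\[
h(\pi)=\E h_2(p),\qquad \mathsf B(\pi)=\E\,2\sqrt{p(1-p)},\qquad\psi(\pi)=\min\{\mathsf B,1-\mathsf B^2\},
\]
where $h_2$ is the binary entropy function.

At the root we apply copies of the kernel with a large $R$. Each side bit and each main column, collected over all copies, becomes a child. At any other node we use the first applicable rule below, where $\psi_0$ is a small absolute constant.
\begin{enumerate}
\item If $n'$ is below the length of the kernel with $R=1$, all bits are \emph{frozen}.
\item If $\mathsf B\le n^{-2}$, all bits are \emph{free}. If $1-\mathsf B^2\le n^{-2}$, all bits are frozen.
\item If $\psi\le\psi_0$, we apply $(x_1,x_2)\mapsto(x_1+x_2,x_2)$ to pairs and obtain two children, as in \cite{Arikan}.
\item Otherwise, we apply copies of the kernel with $R=1$.
\end{enumerate}
Bits left over by a division are frozen. The whole transform is invertible. The encoder writes the message into the free bits and fixed values into the frozen bits, and inverts the transform node by node. It discards the punctured bits and maps each symbol $U$ to a channel input.

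\subsection{Comparison to Existing Codes}
Coding the successive columns of an inner transform separately is the principle of generalized concatenation \cite{BZ} and of polar codes. The closest earlier works, \cite{GRY} and \cite{WD}, use random kernels. Such a kernel of length $N$ leaves at least of the order of $\sqrt N$ unpolarized bits. Each becomes an instance of length $n/N$ that needs a margin of order $\sqrt{n/N}$. The total margin therefore does not shrink from one stage to the next. The coupled kernel leaves slightly more unpolarized bits, but it delivers them in columns of $b$ conditionally independent bits. Pooling these divides the later margins by almost $\sqrt b$.

The delays inside a chain play the role that coupling plays in \cite{KRU,Qiu}. A similar staggering appears in the universal polar codes of \cite{HU}. Our chains need no termination, so they lose no rate. Replacing a channel by a degraded one is a standard design tool \cite{TV}, and the input mapping is Gallager's \cite{Gallager}.

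\subsection{Decoding}\label{sec:dec}
The decoder visits the children of each node in order. A frozen leaf returns its known values, and a free leaf returns the guesses. Before a child is visited, the guesses and crossover probabilities of its bits are computed from the decoded siblings and rounded. For kernels this uses Proposition \ref{prop:pred}. If the child has one bit per copy, this already gives an instance.

A main column $t$ has several bits per copy, and their crossover probabilities are correlated. Let it have $B_t$ bits in total, and let $X_t(p)$ count those with crossover probability at least $p$. Put $\omega=\ell\log(2n/n')$, where $n'$ is the length of the parent. Given a \emph{margin} $a_t$, define the law $\pi_t$ of the child on the grid by
\begin{align}\label{eq:design}
\pi_t([p,1/2])=\min\Big\{1,\ \frac{\E X_t(p)+a_t+\omega\sqrt{B_t}}{B_t}\Big\},\qquad p>0.
\end{align}
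The margins are specified in Appendix \ref{app:main}. The decoder proceeds in three steps.

\emph{\textbf{Step 1 (Matching):}} Draw $B_t$ independent samples from $\pi_t$ and match them by rank with the actual crossover probabilities. Declare failure if a sample is smaller than its partner.

\emph{\textbf{Step 2 (Degrading):}} Flip each guess independently, so that its crossover probability rises to the matched sample.

\emph{\textbf{Step 3 (Interleaving):}} Pass the bits to the child through a uniformly random permutation, which is part of the code.

Outside the failure event, the child sees exactly the instance $(B_t,\pi_t)$.

\section{Analysis of the Coupled Kernel}\label{sec:analysis}
In this section, we first study a single chain. We then show that the kernel can be decoded quickly, and determine the fluctuations of its columns.

We use the following standard facts.

(F1) If $X$ has $r$ bits, then $\PP(\iota(X|X')>r+x)\le2^{-x}$. Also, $\PP(\iota(X|X',X'')>\iota(X|X')+x)\le2^{-x}$.

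(F2) The first $r$ positions of a stream agree on two distinct inputs with probability at most $2^{-r}$. If $\PP(\iota(W)<r+x)\le\delta$, they are therefore within expected distance $\delta+2^{-x/2}$ of uniform (leftover hash lemma \cite{ILL}). If $\PP(\iota(W)>r-x)\le\delta$, they give $W$ a posterior probability above $1/2$, except with probability $\delta+2^{-x}$.

(F3) If two laws on sequences are at distance $\delta$, their conditional laws for any one term are at expected distance at most $2\delta$. Conversely, $\delta$ is at most the sum of these expected distances. The costs under the two laws differ by at most $1$, except with probability $3\delta$.

(F4) For $M$ independent identically distributed real samples, the number that are at least $p$ is within $x\sqrt M$ of its mean for all $p$, except with probability $2e^{-2x^2}$ \cite{Massart}.

\subsection{Decoding Waves}
\begin{lemma}\label{lem:hash}
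Let $W_1,\dots,W_b$ have any joint law, and let $X$ consist of the first $r_l\ge0$ positions of the stream of $W_l$, for all $l$. Put
\[
g=\min_{S\subseteq\{1,\dots,b\}}\Big[\iota(W_S)+\sum_{l\notin S}r_l\Big].
\]
Then $\PP(|\iota(X)-g|>b+x)\le2^{1-x}$.
\end{lemma}
\begin{IEEEproof}
For each $S$, $\iota(X)$ is at most $\iota(W_S)$ plus the cost of the other streams' bits given $W_S$. The upper bound follows from (F1) and a union bound. For the lower bound, group all inputs by the set $S$ on which they agree with the true one. The mean of $2^{-\iota(X)}$ over the matrices is then at most $2^{b-g}$, and Markov's inequality applies.
\end{IEEEproof}

For the output of a chain up to time $u\ge-3\Gamma$, this gives a function $g(u)$. It is concave and piecewise linear, with integer slopes in $[0,b]$. A common dither translates it in time.

Next, consider a chain with a common $\mu_l$ and a common dither, and let $c_0$ be a number known before the chain starts. Call stream $l$ \emph{active} at time $u$ if $|u-(c_0-o_l)|\le2z'$, where $8z'\le\Delta$. At most one stream is active at a time. The \emph{wave predictor} declares a stream uniform before it is active. While it is active, the predictor uses the posterior law given that stream's earlier bits and the estimates of $W_1,\dots,W_{l-1}$. Afterwards, it completes the stream bit by bit with the more likely value. This yields the estimate of $W_l$ and fixes all later bits of the stream.

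\begin{lemma}\label{lem:wave}
If $\PP(\max_l|c_l-c_0|>z')\le\delta$, the law generated by the wave predictor is within distance $O(b(\delta+2^{-z'/2}))$ of the true law of the output.
\end{lemma}
\begin{IEEEproof}
Let $X_l$ be the $r_l$ bits of stream $l$ that precede its active period. By (F2), $X_l$ is within distance $O(\delta+2^{-z'/2})$ of uniform given $W_1,\dots,W_{l-1}$. The same bound holds for the probability that $W_l$ is the first input to be estimated wrongly. If all estimates are right, the ratio of the predicted to the true probability of the output is at least $\prod_l2^{-r_l}/P(X_l|W_1,\dots,W_{l-1})$. The distance is the mean of the positive part of one minus this ratio. Since $(1-\prod x_l)_+\le\sum(1-x_l)_+$ for $x_l\ge0$, the claim follows.
\end{IEEEproof}

Call a law \emph{simple} if its bits are independent and each is constant or uniform, apart from at most one \emph{soft} bit. The wave predictor outputs simple laws. For Step B we use it with $z'=z$ and with $c_0$ equal to the cost of the $q$ time steps that precede the run. The next lemma holds for every product input law, which allows it to be reused at each level.

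\begin{lemma}\label{lem:cell}
Let the input symbols of a cell be independent, with arbitrary laws. Consider one of its Step B chains.

1) At any fixed time, the law of the emitted bits given the cell's earlier outputs is within distance $2^{-\beta}$ of the wave prediction, except with probability $2^{-\beta}$.

2) The probability that some stream is active during $z$ given consecutive times is $O(\kappa^{-5})$.

Probabilities are over the inputs, matrices and dithers of the cell.
\end{lemma}
\begin{IEEEproof}See Appendix \ref{app:cell}.\end{IEEEproof}

\subsection{Posterior Probabilities}\label{sec:post}
The error $2^{-\beta}$ is much larger than $n^{-1/2}$, so the decoder cannot ignore it. We account for it with a genie. Let $\varphi$ be the posterior law of a table. Search for a simple law $\nu$, whose soft probability is a multiple of $2^{-\beta}$, such that
\begin{align}\label{eq:genie}
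\varphi\ge(1-2^{-\beta/3})\,\nu .
\end{align}
Take the first such law in a fixed order that lists the laws without a soft bit first. If the table equals $x$, the genie stays silent with probability $(1-2^{-\beta/3})\nu(x)/\varphi(x)$ and announces $x$ otherwise. If no $\nu$ exists, it always announces $x$. Given the genie's message, the bits of the table are exactly independent.

An output of level $j$ is produced from the copies of one main column of level $j-1$. These are produced from the copies of one main column of level $j-2$, and so on. We call them the \emph{enclosing columns}. The genie treats them in the order of their levels, and each $\varphi$ is conditioned on the earlier outputs and the earlier messages. Write $\gn_1,\gn_2,\dots$ for the messages of the successive levels. The decoder does not receive them. It sums over all their likely values.

The dithers of the kernel can be fixed so that the next two propositions hold together. We use the same dithers in all copies of the kernel at a node, so the lengths of all instances are deterministic. The matrices remain independent.

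\begin{proposition}\label{prop:pred}
There is an algorithm that, given the side information and the earlier outputs of the kernel, returns a simple law for the next side bit or main column. It runs in time $2^{O(\lambda/\ell)}$, with an absolute implicit constant. The law that it generates is within distance $n^{-10}$ of the true one.
\end{proposition}
\begin{IEEEproof}See Appendix \ref{app:pred}.\end{IEEEproof}

\subsection{Fluctuations}
Let $N$ be the number of source symbols in the kernel. Let it have $T_{\rm C}$ main columns, with $b_{\rm C}$ positions each. Let $y_t$ be the number of streams in column $t$ that have not yet become active. For a Step A chain of level $1$, let $D(u)$ be the right derivative of $g(u)$. Let $\bar D(u)$ be the sum of $D(u)$ over all such chains in the kernel.

\begin{proposition}\label{prop:shape}
The kernel has the following properties.

1) $\lambda^2\le N\le\lambda^{141}$, $\kappa^2\le b_{\rm C}\le\kappa^4$, and $T_{\rm C}b_{\rm C}\le\ell^{O(1)}\sqrt N$. There are $O(N)$ punctured bits, and at most $N$ if $R=1$.

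2) The conditional entropy of each side bit is negligibly far from $0$ or from $1$.

3) There are weights $\alpha_{tu}\ge0$ with $\sum_t\alpha_{tu}=1$, indexed by the main times $u$ of the first step, such that
\[
\sum_t\sd\Big(y_t-\sum_u\alpha_{tu}\bar D(u)\Big)\le\ell^{-5}\sqrt N .
\]
\end{proposition}
\begin{IEEEproof}See Appendix \ref{app:shape}.\end{IEEEproof}

By Lemma \ref{lem:split}, every $D(u)$ is close to a nondecreasing affine function of the same variable $Z$. The columns therefore overflow essentially together, and their margins add up to the margin for $Z$ alone.

\begin{proposition}\label{prop:margin}
Suppose that the variance of $Z$ for one symbol tends to $V$. For all $\epsilon\in(0,1)$ and $\delta>0$ there are constants $R$ and $\eta>0$, and margins $a_t$ for the root, such that for large $n$
\begin{align}
\sum_ta_t\le\sqrt{nV}\,Q^{-1}(\epsilon)+\delta\sqrt n,
\end{align}
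and, with probability at least $1-\epsilon+\eta$, $X_t(p)\le\E X_t(p)+a_t$ for all $t$ and all $p>0$.
\end{proposition}
\begin{IEEEproof}See Appendix \ref{app:margin}.\end{IEEEproof}

\section{Achieving the Dispersion}
We now state the main results. Running times are worst-case, on a random-access machine that holds a description of the code. The length of this description obeys the same bound as the running time.

\begin{theorem}\label{thm:source}
There is an absolute constant $c^*$ with the following property. Let $(U,Y)$ be a source with $\Var Z\to V$, let $\epsilon\in(0,1)$ and $\delta>0$, and let $n$ be large. There are an invertible linear transform of $U^n$ and $P$ punctured bits, and a set $\mathcal F$ of its outputs, with
\begin{align}\label{eq:frozen}
|\mathcal F|-P\le nH(U|Y)+\sqrt{nV}\,Q^{-1}(\epsilon)+\delta\sqrt n,
\end{align}
such that the input is recovered from $Y^n$ and the outputs in $\mathcal F$ with error probability at most $\epsilon$. The transform, its inverse and the decoder take time at most $n^{1+c^*/\log\log n}$.
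\end{theorem}
\begin{IEEEproof}See Appendix \ref{app:main}.\end{IEEEproof}

\begin{theorem}\label{thm:channel}
For every DMC and every $\epsilon\in(0,1)$ there are codes of length $n$, with average block error probability at most $\epsilon$, that carry
\begin{align}
n\mathsf C-\sqrt{n\mathsf V_\epsilon}\,Q^{-1}(\epsilon)-o(\sqrt n)
\end{align}
bits. Their encoders and decoders are deterministic and run in time $n^{1+O(1/\log\log n)}$.
\end{theorem}
\begin{IEEEproof}
Take a capacity-achieving input law whose information density has variance $\mathsf V_\epsilon$. Round it to multiples of $2^{-\lambda}$, keeping its support. Round the transition probabilities to multiples of $2^{-3\lambda}$, keeping their zeros. The second rounding changes any block error probability by $o(1)$. Together the roundings change the mutual information by $O(1/n)$ and the variance by $o(1)$.

Let $U$ be uniform on $\F_2^\lambda$, read as an integer. Let the channel input be $f(U)$, where the preimages under $f$ are intervals of the appropriate lengths. An interval is a disjoint union of at most $2\lambda$ affine subspaces. Also, $\iota(U)$ equals $\lambda$ minus the information density, which is bounded. Hence $(U,Y)$ is a source with $H(U|Y)=\lambda-\mathsf C+O(1/n)$ and $V=\mathsf V_\epsilon$.

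Apply Theorem \ref{thm:source} with an error probability slightly below $\epsilon$. If the message and the frozen values are uniform, then so is the input of the transform. Thus some fixed frozen values give error probability at most $\epsilon$. The number of free bits is
\[
n\lambda+P-|\mathcal F|\ge n\mathsf C-\sqrt{n\mathsf V_\epsilon}\,Q^{-1}(\epsilon)-2\delta\sqrt n.
\]
Since $c^*$ does not depend on $\delta$, we may let $\delta$ tend to zero slowly with $n$.
\end{IEEEproof}

\begin{remark}
By \eqref{eq:normal}, both terms in Theorem \ref{thm:channel} are optimal. The result is purely asymptotic. The parameters were chosen to keep the proof short, they require astronomically large $n$, and the $o(\sqrt n)$ term decays very slowly. Good matrices and dithers are shown to exist by averaging, and we make no claim about the time needed to find the code.
\end{remark}

\section{Conclusions}
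We proved that the normal approximation is attainable on every DMC with almost-linear-time encoding and decoding. Coupling is used in two ways. It makes all columns of the first kernel respond to one common fluctuation, and it creates wide columns of independent bits, which makes the margins of the later stages summable. It remains open whether the same rate is attainable in time $O(n\log n)$, and whether it is attainable by belief propagation on a turbo-like graph.

\appendices
\section{Proof of Lemma \ref{lem:split}}\label{app:split}
The idea is to remove a small linear fraction of $Z$ at each of many scales, using a rare event whose own fluctuation is even smaller. This is akin to superconcentration \cite{Chatterjee}.

Fix a large $\tau$ and put $\gamma_0=Q(\tau)$. For a standard normal $\mathcal N$, the overshoot above $\tau$ is dominated by an exponential variable of rate $\tau$. Hence $\E(\mathcal N-\tau)_+^2\le2\gamma_0/\tau^2$. If $(X,Z)$ is jointly Gaussian and $r=\E X-\tau\sd(X)$, Gaussian integration by parts gives
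\begin{align}\label{eq:tail}
(X-r)_+=X-r+(r-X)_+=\text{const}+(1-\gamma_0)X+\chi,
\end{align}
where $\chi$ is uncorrelated with $X$ and $Z$, and $\Var\chi\le2\gamma_0\Var(X)/\tau^2$.

We build the map in stages. After stage $j$, some bits have been split off. Let $X_j$ be the cost of the remaining bits given these. We start with one symbol and nothing split off, so $X_0=Z+\text{const}$. In the next stage, take $M$ independent copies and add one punctured bit to each remainder. Let $X$ be the total cost of the remainders. Split off the first $r=\lfloor\E X-\tau\sd(X)\rfloor$ bits of their joint stream. For large $M$ we have $r\ge0$, because $\E X\ge M$ and $\sd(X)=O(\sqrt M)$.

By Lemma \ref{lem:hash} with $b=1$, $X_{j+1}$ equals $(X-r)_+$ up to an error with absolute exponential tails. By induction, all centered costs have exponential tails uniformly in $n$. The central limit theorem for $(X,Z)$, with convergence of second moments, therefore holds uniformly in $n$ as $M\to\infty$.

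Let $k$ be the current number of symbols, and let $v$ exceed the variance of $Z$ per symbol by at least $1$. The map $x\mapsto(x-r)_+$ is $1$-Lipschitz, so large values of $M$ keep $\Var X_j\le vk$. By \eqref{eq:tail}, the numbers $e_j=\Var(X_j-(1-\gamma_0)^jZ)/k$ satisfy
\[
e_{j+1}\le(1-\gamma_0)^2e_j+3\gamma_0v/\tau^2
\]
if $M$ is large enough at each stage. Since $e_0=0$, we get $e_j\le3v/\tau^2$ for all $j$. Summing over independent copies preserves this bound.

For $0\le l<b$, let $j_l$ be the first $j$ with $(1-\gamma_0)^j\le1-l/b$. Stop after stage $j_{b-1}$. For $l<b$, let $W_l$ collect the bits split off in stages $j_{l-1}+1,\dots,j_l$, and let $W_b$ be the final remainder. Up to a constant, $c_l$ is the sum of all copies of $X_{j_{l-1}}$ minus the sum of all copies of $X_{j_l}$, the latter being absent for $l=b$. Thus $\Var(c_l-Z/b)=O(\tau^{-2}+\gamma_0^2)\,vk_0$, with an absolute constant. This is at most $\rho^2k_0$ for large $\tau$.

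\section{Proof of Lemma \ref{lem:cell}}\label{app:cell}
The run is fed by $m\le\kappa^{26}$ independent copies of a Step A chain, or of one of its streams. Each copy has a function $g$ with at most $R^2$ corners and slopes in $[0,R^2]$. Its dither is uniform on $\kappa^{52}$ values. The run and the preceding segment cover $(L+1)q$ times. A corner falls among them with probability at most $2R^2Lq/\kappa^{52}\le1/m$. So at most $4\beta$ copies have such a corner, except with probability $1/(4\beta)!\le2^{-4\beta}$.

For a copy without a corner, $g$ increases by the same amount on all $L+1$ segments. For the other copies, the increases differ by at most $R^2q$. The errors in Lemma \ref{lem:hash} are independent across copies and have exponential tails. At each segment boundary their sum is $O(m+\beta)$, except with probability $2^{-4\beta}$. Hence
\[
\max_l|c_l-c_0|\le4\beta R^2q+O(m+\beta)\le z,
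\]
except with probability $(L+3)2^{-4\beta}$. Lemma \ref{lem:wave} gives distance at most $2^{-3\beta}$. Part 1) follows from (F3) and Markov's inequality.

The active periods have length at most $4z+1$ and spacing $\kappa^{32}$. They are shifted by the Step B dither, which is uniform and independent of $c_0$. The probability in part 2) is therefore at most $(5z+1)/\kappa^{32}$.

\section{Proof of Proposition \ref{prop:pred}}\label{app:pred}
We treat the dithers as random until the last paragraph.

\emph{1) The genie rarely speaks.} Suppose that $\varphi$ is within distance $2^{-\beta}$ of a simple law. Round the soft probability of that law to a multiple of $2^{-\beta}$, and to $0$ or $1$ if it is within $2^{-\beta/2}$ of these. The resulting $\nu$ has atoms of size at least $2^{-L-\beta/2-1}$. Since $\beta=\kappa L$, it satisfies \eqref{eq:genie}.

Condition on everything that precedes the enclosing column of level $j-1$, and on $\gn_1,\dots,\gn_{j-1}$. The bits of that column are then independent. The cells of level $j$ partition these bits and use fresh matrices and dithers. So these cells are independent, and Lemma \ref{lem:cell} applies to each. They remain independent given their own outputs, which carries the argument to the next level. At level $1$ the source symbols provide the independence.

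Each table is thus announced with probability at most $2^{-\beta/4}$, independently within a level. There are $\poly(\lambda)$ tables. Except with probability $n^{-40}$, each level has at most $200\lambda/\beta$ announcements. The number of message sequences with this property is
\begin{align}\label{eq:paths}
(\poly(\lambda)\,2^L)^{200J\lambda/\beta}=2^{O(\lambda/\kappa)} .
\end{align}

\emph{2) Few bits are soft.} A main column of level $J$ has $G^{J-1}<\lambda\kappa^3$ tables. By Lemma \ref{lem:cell}, the law $\nu$ of each has a soft bit with probability $O(\kappa^{-5})$, independently. The mean number of soft bits is $O(\lambda/\kappa^2)$. By the Chernoff bound, the number exceeds $x=10^5\lambda/\ell$ with probability at most $\kappa^{-x}\le n^{-40}$.

\emph{3) Laws up to level $J$.} Call a message sequence good if it meets the bounds in 1) and, for a main column of level $J$, in 2). Its probability jointly with the observed outputs is a product of factors that each involve one cell. The input law of a cell is a mixture of at most $2^{\kappa^{141}}$ uniform laws on affine subspaces. Each factor, including the search for $\nu$, is therefore computed exactly by Gaussian elimination in time $2^{O(\kappa^{141})}$.

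Summing over the good sequences gives the law of the next output conditioned on the past and on goodness. This law is within expected distance $2n^{-40}$ of the true posterior. For a main column of level $J$, enumerating the soft bits writes it as a mixture of $2^{O(\lambda/\ell)}$ uniform laws on affine subspaces. Its probability for any system of linear equations is then computable in time $2^{O(\lambda/\ell)}$. On data of probability zero the algorithm returns an arbitrary simple law.

\emph{4) Costs in a run of Step C.} Consider the $b_{\rm C}$ columns of a run and the time step before them, whose cost we take as $c_0$. These are fewer than $z$ consecutive times of the same Step B chains. Condition first on $\gn=(\gn_1,\dots,\gn_{J-1})$. Call a cell \emph{quiet} if, at all these times, no stream is active, the posterior is within $2^{-\beta}$ of the wave prediction, and the value lies in the support of that prediction.

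A quiet cell has the same cost at all these times, up to $O(2^{L-\beta})$, namely its number of uniform streams. A cell fails to be quiet with probability $O(\kappa^{-5})$. As in 2), at most $\lambda$ cells fail, except with probability $n^{-40}$. By (F1), a fixed set of at most $\lambda$ cells has cost above $2\lambda L$ at a given time with probability at most $2^{-\lambda L}$. There are $2^{O(\lambda\ell)}$ such sets. So the costs of the columns given $\gn$ agree up to $O(\lambda L)$.

To remove the genie, note that for a column $X$,
\[
\iota(X|\text{past})-\iota(X|\text{past},\gn)=\iota(\gn|\text{past})-\iota(\gn|\text{past},X).
\]
By \eqref{eq:paths}, both terms on the right lie in $[0,50\lambda]$, except with probability $O(n^{-40})$. Altogether $\max_l|c_l-c_0|=O(\lambda L)$, except with probability $n^{-39}$.

\emph{5) Conclusion.} By (F3), the same bound holds, except with probability $n^{-38}$, for the law generated by the computed posteriors of 3), with $c_0$ rounded to an integer. Apply Lemma \ref{lem:wave} to this law with $z'=\lambda L\ell$. The wave predictor needs only the probabilities of linear systems, which 3) provides. We round all predictions to multiples of $2^{-20\lambda}$. The total distance is at most $n^{-19}$ on average over the dithers. By Markov's inequality, it is at most $n^{-10}$ for all but a fraction $o(1)$ of the dithers.

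\section{Proof of Proposition \ref{prop:shape}}\label{app:shape}
\emph{1) Sizes.} Let a block after step $i$ have $N_i$ source symbols and $\Pi_i$ main bit positions. Then $\Pi_1\le\ell^3\sqrt{N_1}$. For $i\ge2$, Table \ref{tab} shows that every chain satisfies
\begin{align}\label{eq:range}
b\Gamma\le\ell^3\sqrt m\times(\text{number of input positions taken from one copy}).
\end{align}
It has $b(\Lambda_i+4)\Gamma$ main positions, and $N_i=mN_{i-1}$. By induction,
\begin{align}\label{eq:mass}
\Pi_i\le\ell^{2\cdot10^i}\sqrt{N_i}.
\end{align}
The chains of step $i$ add $2\Pi_i=o(N_i)$ punctured bits per block. Each level multiplies the length by a factor between $\kappa^{100}$ and $\kappa^{140}$. Together with Table \ref{tab}, this gives part 1).

\emph{2) Thresholds move together.} The dithers are again random for now. Define the \emph{load} of a segment as its cost, and the load of a table as the value $w(u)$ of its chain. Loads are added over segments or tables that are emitted together. For a chain of step $i\ge2$, let $b\xi$ be the total load of its inputs minus its mean. We claim that typically
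\begin{align}\label{eq:together}
|\xi|\le\Gamma,\qquad|\theta_l-l\Delta-\xi|\le2\Delta\quad\text{for all }l .
\end{align}
By (F1), all variables involved have moments bounded by $\poly(\lambda)$. We may therefore truncate them at their typical bounds and use Hoeffding's inequality.

In Step B, $\xi$ is a sum of $m$ independent terms that are typically $O(q)$. So typically $|\xi|=O(\ell q\sqrt m)\le\Gamma$. The costs $c_l$ agree up to $2z$ by Appendix \ref{app:cell}.

In Step A, the genie is typically silent and $\nu$ is within distance $2^{1-\beta/3}$ of the wave prediction. Up to $O(1)$ bits, the last $w(u)$ bits of the table are then uniform and the others are constant. So each residue class typically has cost $w(u)/G+O(\ell^2)$. Summing over the copies gives $|c_l-\E c_l-\xi|=O(\ell^3\sqrt m)\le\Delta/2$ and $|\xi|\le\ell(L/G)\sqrt m\le\Gamma$.

In Step C, $|\xi|\le K$. Part 4) of Appendix \ref{app:pred} shows that every $c_l$ is typically within $O(\lambda L)$ of every load in the run. This proves \eqref{eq:together}.

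\emph{3) Side bits.} By \eqref{eq:together}, all thresholds typically lie among the main times, at least $\Gamma/2$ away from both ends. In the first step the same follows from Bernstein's inequality. Apply (F2) to the streams in order. The early side bits are negligibly far from uniform. The late side bits are determined by the preceding outputs with negligible error. The genie is typically silent, so its messages have negligible entropy and can be dropped from the conditioning. Part 2) follows.

\emph{4) Linear response.} Under \eqref{eq:together}, $w(u)$ is within $3$ of $b-(u-\xi)/\Delta$ clipped to $[0,b]$. Let $\alpha_u=1/(b\Delta)$ for $0<u\le b\Delta$, and $\alpha_u=0$ otherwise. For $2\Gamma<u\le b\Delta-2\Gamma$ there is no clipping, so $w(u)-\alpha_ub\xi$ is within $3$ of a constant. At the other $8\Gamma$ main times it is within $O(\Gamma/\Delta)$ of a constant. Since $b\ge\kappa\ge\Lambda_i^2$,
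\begin{align}\label{eq:response}
\sum_{u\text{ main}}\sd\big(w(u)-\alpha_ub\xi\big)=O\Big(b\Delta+\frac{\Gamma^2}{\Delta}\Big)=O\Big(\frac{b\Gamma}{\Lambda_i}\Big).
\end{align}
By Lemma \ref{lem:hash}, a segment of stream $l$ at a level $j\ge2$ typically has cost $\#\{u\text{ in the segment}:\theta_l>u\}+O(\ell^2)$. A segment of level $1$ typically has cost $\sum_uD(u)+O(\ell^2)$.

Thus each step distributes every input load over its output columns with nonnegative weights that sum to one. Chains in lockstep use the same weights. By \eqref{eq:range}, \eqref{eq:mass} and \eqref{eq:response}, the standard deviations of the errors made in step $i$ sum to
\[
O\big(\ell^3\Pi_{i-1}\sqrt m/\Lambda_i+\ell^2\Pi_i/q\big)\le\ell^{-10}\sqrt{N_i},
\]
where the first term is absent for $i=1$. Summing $m$ independent copies multiplies a standard deviation by $\sqrt m$. Redistribution does not increase a sum of standard deviations. Finally, $y_t$ is typically within $1$ of $w(u)$, which adds $O(T_{\rm C})$. Composing the steps gives part 3) with $O(\ell^{-10})$ in place of $\ell^{-5}$.

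The standard deviation given the dithers is on average at most the unconditional one. By Markov's inequality, parts 2) and 3) hold for all but a fraction $o(1)$ of the dithers. We fix dithers for which Proposition \ref{prop:pred} holds as well.

\section{Proof of Proposition \ref{prop:margin}}\label{app:margin}
In parts 1)--3) of this appendix, implicit constants depend on $V$ and $\eta$ but not on $R$, and $n$ is large in terms of $R$. The root contains $M_1$ independent Step A chains of level $1$. Each has $\sigma^2$ symbols, where $\sigma=(1+o(1))R^3\Delta$ and $M_1\sigma^2=(1-o(1))n$. Let $S(u)$ be the sum of $D(u)-\E D(u)$ over these chains, and let $Z_{\rm tot}$ be the sum of their $Z$. Put
\[
x_n=\sqrt{nV}\,Q^{-1}(\epsilon)+\delta\sqrt n/2 .
\]
There is $\eta>0$ such that $\PP(Z_{\rm tot}>x_n)\le\epsilon-4\eta$ for large $n$. This follows from the central limit theorem if $V>0$ and from Chebyshev's inequality if $V=0$.

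\emph{1) One chain.} By Lemma \ref{lem:split} and Chebyshev's inequality, all $c_l-\E c_l$ are within $\Delta/4$ of $Z/R^2$, except with probability $O(R^{-42})$. In that case the thresholds increase, with gaps of at least $\Delta/3$.

Normalize $g$ by a constant so that the term $S=\emptyset$ equals $R^2u$. By (F1), typically $\iota(W_S)\ge\sum_{l\in S}c_l-R^2\ell^2$ for all $S$. Hence $g(u)\ge\sum_l\min\{\theta_l,u\}-R^2\ell^2$. If the thresholds increase, the initial segment $S=\{l:\theta_l<u\}$ gives $g(u)\le\sum_l\min\{\theta_l,u\}$. Both functions are concave with integer slopes. It follows that $D(u)$ is within $4$ of $R^2-u/\Delta+Z/(R^2\Delta)$ clipped to $[0,R^2]$. It equals the clipped value when this expression is outside $[-4,R^2+4]$.

Let $\alpha_u=1/(R^2\Delta)$ for $0<u\le R^2\Delta$, and $\alpha_u=0$ otherwise. Let $d(u)$ be the distance from $u$ to $\{0,R^2\Delta\}$. By Rosenthal's inequality, all fixed moments of $Z/\sigma$ and $(c_l-\E c_l)/\sigma$ are $O(1)$. For every value of the dither we obtain $\sd(D(u)-\alpha_uZ)=O(r(u))$, where
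\[
r(u)=\mathbf 1\{0<u\le R^2\Delta\}+R\min\{1,(R\Delta/d(u))^2\}+R^{-8},\qquad\sum_{|u|\le R\sigma}r(u)=O(\sigma/R).
\]

Write $D(u)=\sum_{k=1}^{R^2}\mathbf 1\{\tau_k>u\}$, where the integers $\tau_k$ are the corners of $g$, rounded up and counted with multiplicity. By the bound on $\iota(W_S)$, they typically lie within $R^2\ell^2+1$ of $[\min\theta_l,\max\theta_l]$. So $\PP(|\tau_k|\ge|u|)=O(R^2(\sigma/|u|)^{80})$ for all main times with $|u|\ge R\sigma$.

\emph{2) Oscillations.} Consider $M_1$ independent real variables with average law $\bar P$. With probability $1-O(x^{-4})$, the number that fall in an interval $I$ deviates from its mean by
\begin{align}\label{eq:osc}
O\big(x\sqrt{M_1}\,(\bar P(I)^{1/8}+M_1^{-1/12})\big),
\end{align}
simultaneously for all $I$. To see this, make $\bar P$ uniform on $[0,1]$ by a randomized monotone map. The count in a dyadic interval of length $2^{-k}\ge M_1^{-3/4}$ has fourth central moment at most $4M_1^24^{-k}$. So some interval of that length deviates by more than $x\sqrt{M_1}2^{-k/8}$ with probability at most $4x^{-4}2^{-k/2}$. Every interval is a union of at most two dyadic intervals of each length and two end pieces, each contained in a dyadic interval of the smallest length. This gives \eqref{eq:osc}. We apply it to each of the $R^2$ families $\tau_k$, with $x=O(\sqrt R)$ and total failure probability $\eta$.

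\emph{3) All times together.} Choose a grid of at most $R^{90}$ integers in $[-R\sigma,R\sigma]$ with gaps at most $\Delta$. Include the least integer of this range, the points $1$ and $R^2\Delta+1$, and the quantiles at the multiples of $R^{-80}$ of the average law of each $\tau_k$. By the central limit theorem and a union bound, except with probability $\eta$,
\[
S(u)\le\alpha_uZ_{\rm tot}+O\big(r(u)\sqrt{M_1\log R}\big)
\]
at all grid points. For another $|u|\le R\sigma$, pass to the last grid point before $u$. This leaves $\alpha_u$ unchanged and changes $r(u)$ by a bounded factor. By \eqref{eq:osc}, it changes $S(u)$ by $O(R^{-7}\sqrt{M_1})$. For main times with $|u|>R\sigma$, apply \eqref{eq:osc} to half-lines. This gives $|S(u)|=O(R^3(\sigma/|u|)^{10}\sqrt{M_1})$.

Since $\sum_u\alpha_u=1$, there are numbers $s_u$ such that $S(u)\le s_u$ for all main $u$ with probability at least $1-\epsilon+2\eta$, and
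\[
\sum_us_u\le x_n+O\big(\sqrt{n\log R}/R\big).
\]
We choose $R$ so that the last term is at most $\delta\sqrt n/4$.

\emph{4) The columns.} Let $M=\lfloor n/N\rfloor$ be the number of kernels. The residuals in part 3) of Proposition \ref{prop:shape} are bounded by $\poly(\lambda)$. Let $e_t$ be their standard deviations. By Bernstein's inequality, the centered sum of the $t$-th residual over the kernels is typically at most $\ell(e_t+1)\sqrt M$.

One kernel contributes to $X_t(p)$ its $y_t$ uniform bits, and one more bit if an active stream has crossover probability at least $p$. Blanks among the streams not yet active change this count only with probability $O(n^{-10})$, by Proposition \ref{prop:pred}. By (F4), the contribution of the active streams typically deviates from its mean by at most $\ell\sqrt M$ for all $p$. So the margins
\[
a_t=\sum_u\alpha_{tu}s_u+\ell(e_t+3)\sqrt M
\]
hold with probability at least $1-\epsilon+\eta$. By Proposition \ref{prop:shape}, their sum is $\sum_us_u+o(\sqrt n)$.

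\section{Proof of Theorem \ref{thm:source}}\label{app:main}
We use the tree of Section \ref{sec:enc}. At the root we take the margins of Proposition \ref{prop:margin}, with $\delta/2$ in place of $\delta$. The right side of \eqref{eq:design} is then nonnegative, because the event in that proposition has positive probability. At any other kernel node, with $M$ copies, we take $a_t=\omega b_{\rm C}\sqrt M$. By (F4), applied to each of the $b_{\rm C}$ positions, this margin fails with probability at most $2b_{\rm C}e^{-2\omega^2}$. When the margin holds, (F4) also shows that the matching step fails with probability at most $2e^{-2\omega^2}$.

\emph{1) A potential function.} Let $\gamma=10^{-6}$. Give an instance the potential
\[
\Phi=(n')^{1/2-\gamma}\,\psi^{\gamma/4},
\]
and give the root the potential $n^{1/2-\gamma}$. We claim that the children of a node have at most $0.9$ times its potential.

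At a kernel node, the side bits have negligible $\psi$ by Proposition \ref{prop:shape}, since $\mathsf B^2\le h\le\mathsf B$. The main columns contribute at most
\[
T_{\rm C}(b_{\rm C}M)^{1/2-\gamma}\le\ell^{O(1)}N^\gamma b_{\rm C}^{-1/2}(n')^{1/2-\gamma}=o\big((n')^{1/2-\gamma}\big).
\]
As $\psi>\psi_0$, the claim holds there.

Under rule 3, the children have parameters $\mathsf B^2$ and $\mathsf B^-$, where $\mathsf B\sqrt{2-\mathsf B^2}\le\mathsf B^-\le2\mathsf B$ \cite{Arikan,KU}. After rounding, their values of $\psi$ are at most $3\psi$ and $2\psi^2$, in some order. The ratio of the potentials is at most $2^{\gamma-1/2}(3^{\gamma/4}+(2\psi_0)^{\gamma/4})$. This is below $0.9$ for small $\psi_0$. Consequently,
\begin{align}\label{eq:pot}
\sum_{\text{all nodes}}\Phi\le10\,n^{1/2-\gamma}.
\end{align}
In particular, only $O(n^{1/2-\gamma/2})$ nodes have $\psi\ge n^{-2}$. These include all internal nodes, so the tree has at most $n^{1/2-\gamma/2}\poly(\lambda)$ nodes.

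\emph{2) Error probability.} By Proposition \ref{prop:pred} and Section \ref{sec:dec}, as long as no error has occurred, each child sees its nominal instance, up to distance $O(n^{-10})$ per bit. We may therefore add up the failure probabilities of the nodes under their nominal laws. The root fails with probability at most $\epsilon-\eta+o(1)$. By \eqref{eq:pot}, there are $O(2^{k/2})$ kernel nodes with $2^{-k-1}n<n'\le2^{-k}n$. Each one other than the root fails with probability at most $\poly(\lambda)e^{-2\ell^2(k+1)^2}$, and the sum is $o(1)$. A free bit is wrong with probability at most $n^{-2}$. All nodes together have $n^{1+o(1)}$ bits by 4) below. So the error probability is below $\epsilon-\eta/2$.

We truncate the decoder's random numbers to $O(\lambda)$ bits. We then fix them, the samples, the permutations and the matrices by averaging. The number of frozen bits does not depend on these choices.

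\emph{3) Number of frozen bits.} Call $n'h(\pi)$ the entropy of an instance. By \eqref{eq:design} and integration with respect to $dh_2(p)$, the entropy of a main-column child exceeds the mean predicted entropy of its bits by at most $a_t+\omega\sqrt{B_t}$. By invertibility, the chain rule and Proposition \ref{prop:pred}, the predicted entropies of all children add up to the entropy of the processed input plus the number of new punctured bits. The error in this identity is $O(n^{-9})$ per bit.

At the root, the excess is $\sum_ta_t+o(\sqrt n)$, because $\omega T_{\rm C}\sqrt{b_{\rm C}M}\le\ell^{O(1)}\sqrt n/\kappa$. At any other kernel node it is at most $2\omega T_{\rm C}b_{\rm C}\sqrt M\le\ell^{O(1)}\omega\sqrt{n'}$. Such nodes have $n'\le n/\lambda$. By \eqref{eq:pot}, their total excess is at most
\[
\ell^{O(1)}\,n^{1/2-\gamma}\max_{n'\le n/\lambda}\omega\,(n')^\gamma\le\ell^{O(1)}\lambda^{-\gamma}\sqrt n=o(\sqrt n).
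\]
Leftover bits and rule 1 freeze $\poly(\lambda)$ bits per node, hence $o(\sqrt n)$ bits in total. A bit frozen under rule 2 has entropy at least $1-n^{-2}$. Summing over the tree gives \eqref{eq:frozen}.

\emph{4) Running time.} The root multiplies the number of bits by $O(1)$. Every other kernel node at most doubles it, and its children are shorter by a factor of at least $\lambda$. A path in the tree has $O(\lambda)$ nodes, of which at most $\lambda/\log\lambda$ are kernel nodes. All nodes together therefore have at most $n2^{\lambda/\log\lambda}\poly(\lambda)$ bits. Storing, applying or inverting a kernel costs $\poly(\lambda)$ per bit, as does sorting. Prediction costs $2^{O(\lambda/\ell)}$ per bit. The total is $n^{1+O(1/\log\log n)}$, and for large $n$ the constant in the exponent is absolute.

\begin{thebibliography}{99}
\bibitem{turbo} C.~Berrou, A.~Glavieux, and P.~Thitimajshima, ``Near Shannon limit error-correcting coding and decoding: Turbo-codes,'' in \emph{Proc. IEEE ICC}, 1993, pp. 1064--1070.
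\bibitem{ldpc} R.~G. Gallager, \emph{Low-Density Parity-Check Codes}. MIT Press, 1963.
\bibitem{KRU} S.~Kudekar, T.~Richardson, and R.~L. Urbanke, ``Spatially coupled ensembles universally achieve capacity under belief propagation,'' \emph{IEEE Trans. Inf. Theory}, vol.~59, no.~12, 2013.
\bibitem{Kasai} K.~Kasai, ``Spatially coupled MacKay--Neal codes achieve capacity on BMS channels at fixed degrees,'' arXiv:2609.15526, 2026.
\bibitem{Moloudi} S.~Moloudi, M.~Lentmaier, and A.~Graell i Amat, ``Spatially coupled turbo-like codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~63, no.~10, 2017.
\bibitem{Qiu} M.~Qiu, X.~Wu, J.~Yuan, and A.~Graell i Amat, ``Generalized spatially-coupled parallel concatenated codes with partial repetition,'' arXiv:2201.09414, 2022.
\bibitem{Strassen} V.~Strassen, ``Asymptotische Absch\"atzungen in Shannons Informationstheorie,'' in \emph{Trans. Third Prague Conf. Inf. Theory}, 1962, pp. 689--723.
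\bibitem{Hayashi} M.~Hayashi, ``Information spectrum approach to second-order coding rate in channel coding,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, no.~11, 2009.
\bibitem{PPV} Y.~Polyanskiy, H.~V. Poor, and S.~Verd\'u, ``Channel coding rate in the finite blocklength regime,'' \emph{IEEE Trans. Inf. Theory}, vol.~56, no.~5, 2010.
\bibitem{Arikan} E.~Ar{\i}kan, ``Channel polarization: A method for constructing capacity-achieving codes for symmetric binary-input memoryless channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, no.~7, 2009.
\bibitem{GX} V.~Guruswami and P.~Xia, ``Polar codes: Speed of polarization and polynomial gap to capacity,'' \emph{IEEE Trans. Inf. Theory}, vol.~61, no.~1, 2015.
\bibitem{HAU} S.~H. Hassani, K.~Alishahi, and R.~L. Urbanke, ``Finite-length scaling for polar codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~60, no.~10, 2014.
\bibitem{FHMV} A.~Fazeli, S.~H. Hassani, M.~Mondelli, and A.~Vardy, ``Binary linear codes with optimal scaling: Polar codes with large kernels,'' arXiv:1711.01339, 2017.
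\bibitem{GRY} V.~Guruswami, A.~Riazanov, and M.~Ye, ``Ar{\i}kan meets Shannon: Polar codes with near-optimal convergence to channel capacity,'' arXiv:1911.03858, 2019.
\bibitem{WD} H.-P. Wang and I.~Duursma, ``Polar codes' simplicity, random codes' durability,'' arXiv:1912.08995, 2019.
\bibitem{RM} ``Optimal finite-length scaling for Reed--Muller codes on the BEC,'' arXiv:2612.22719, 2026.
\bibitem{BZ} E.~L. Blokh and V.~V. Zyablov, ``Coding of generalized concatenated codes,'' \emph{Probl. Inf. Transm.}, vol.~10, no.~3, 1974.
\bibitem{HU} S.~H. Hassani and R.~Urbanke, ``Universal polar codes,'' in \emph{Proc. IEEE ISIT}, 2014.
\bibitem{TV} I.~Tal and A.~Vardy, ``How to construct polar codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~59, no.~10, 2013.
\bibitem{Gallager} R.~G. Gallager, \emph{Information Theory and Reliable Communication}. Wiley, 1968.
\bibitem{ILL} R.~Impagliazzo, L.~A. Levin, and M.~Luby, ``Pseudo-random generation from one-way functions,'' in \emph{Proc. ACM STOC}, 1989, pp. 12--24.
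\bibitem{Massart} P.~Massart, ``The tight constant in the Dvoretzky--Kiefer--Wolfowitz inequality,'' \emph{Ann. Probab.}, vol.~18, no.~3, 1990.
\bibitem{Chatterjee} S.~Chatterjee, \emph{Superconcentration and Related Topics}. Springer, 2014.
\bibitem{KU} S.~B. Korada and R.~L. Urbanke, ``Polar codes are optimal for lossy source coding,'' \emph{IEEE Trans. Inf. Theory}, vol.~56, no.~4, 2010.
\end{thebibliography}
\end{document}
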